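\documentclass[letterpaper,leqno]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title{On Polynomial Solvability of Multiobjective Minimum Cut for Hypergraphs and Symmetric Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Armon and Zwick~\cite{AZ} showed that the global minimum cut problem in graphs remains polynomial with any fixed number $t$ of cost functions. This was later extended to hypergraphs of bounded rank, while the best running time for general hypergraphs is quasi-polynomial~\cite{CCZ}. This paper gives a deterministic polynomial-time algorithm for every fixed $t$. It works for arbitrary symmetric submodular functions and computes the whole Pareto front, which is shown to have $n^{O(t)}$ points on $n$ vertices. The proof uncrosses a cut with a family of tight sets, a step resembling one in Chan's tightness proof for the mutual dependence bound~\cite{chan}. Counter-examples show that the exponent must grow linearly with $t$ and that symmetry is needed.
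\end{abstract}

\section*{Acknowledgment}
The steps of taking unions of tight sets and reading off a partition have analogues in Chan~\cite{chan}. Random contraction is due to Karger and Stein~\cite{KS}. Contracting with respect to an objective in which many vertices have large degree is an idea of Beideman, Chandrasekaran and Xu~\cite{BCX}. The treatment of hereditary constraints follows Goemans and Soto~\cite{GS}, and the reduction from interdiction to budgeted cuts follows Zenklusen~\cite{Zen}.

\section{Introduction}

Suppose that a network has to be split in two, and that every link carries several kinds of cost. The \emph{budgeted minimum cut} problem asks for the split that is cheapest in one cost subject to budgets on the others. The \emph{Pareto front} problem asks for all the optimal trade-offs at once.

If two prescribed vertices must be separated, the problem is NP-hard already for two costs in a graph~\cite{PY}. Without this requirement, one expects it to be easier. A good cut has to compete with every cut that isolates a single vertex, and so it cannot be too complicated. Is this still true when a link may join any number of vertices? Is it true when the cost of a split is the mutual information between its two sides?

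For graphs, Armon and Zwick~\cite{AZ} solve the budgeted problem in polynomial time for a fixed number $t$ of costs. They use the fact that only polynomially many cuts are within a constant factor of the minimum~\cite{KS}. Aissi, Mahjoub, McCormick and Queyranne~\cite{AMMQ} bound the Pareto front by a polynomial for graphs and for hypergraphs of bounded rank, and Beideman, Chandrasekaran and Xu~\cite{BCX} improve the bounds. For unbounded rank, the number of near-minimum cuts can be exponential, and these methods fail. Chandrasekaran, Chekuri and Zhu~\cite{CCZ} recently obtained a quasi-polynomial running time for general hypergraphs. To our knowledge, polynomial solvability has remained open even for $t=2$. We prove it for every fixed $t$, with a deterministic algorithm that needs only value oracles for $t$ symmetric submodular functions. Both questions above therefore have a positive answer.

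The method has a parallel in secret-key agreement. Chan~\cite{chan} starts from the constraints that an optimal dual solution certifies to be tight, takes their unions by the polymatroidal structure, and arrives at a partition of the terminals. Our tight sets are the fundamental cuts of a Gomory--Hu tree. A Pareto-optimal cut need not be tight for any objective, so we record the slack released by each union. The total slack is small enough to yield a partition whose blocks can be merged with little risk.

\section{Preliminaries}

Let $V$ be a set of $n\geq2$ vertices. A \emph{cut} is a nonempty proper subset of $V$. It \emph{separates} a pair of vertices if it contains exactly one of them. A function $g:2^V\to\mathbb{R}$ is \emph{symmetric submodular} if $g(A)=g(V\setminus A)$ and
\begin{equation}
g(A)+g(B)\geq g(A\cup B)+g(A\cap B)\label{eq:sub}
\end{equation}
for all $A,B\subseteq V$. We write $g(v)$ for $g(\{v\})$, and $y(D)$ for $\sum_{u\in D}y_u$ when $y$ is a vector. The main example is $g(B)=w(\delta(B))$, where $w\geq0$ is a cost on the hyperedges of a hypergraph and the \emph{cut-set} $\delta(B)$ consists of the hyperedges meeting both $B$ and $V\setminus B$. Given a partition $\cP$ of $V$, the restriction of $g$ to unions of blocks is a symmetric submodular function with ground set $\cP$.

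Let $g_1,\dots,g_t$ be symmetric submodular, and let $\cH$ be a family of subsets of $V$ that is \emph{hereditary}, meaning closed under taking subsets. A cut is \emph{admissible} if it belongs to $\cH$. The unconstrained problem has $\cH=2^V$, and other choices express, for example, upper bounds on vertex weights. A cut $A$ \emph{dominates} $B$ if $g_i(A)\leq g_i(B)$ for all $i$. The \emph{Pareto front} is the set of coordinatewise minimal vectors $(g_1(B),\dots,g_t(B))$ over admissible cuts $B$. The cuts attaining these vectors are \emph{Pareto-optimal}.

The functions and $\cH$ are given by oracles. Running time counts oracle calls, arithmetic operations and comparisons. A randomized algorithm may also sample from an explicitly listed distribution.

We use two published results. First, a submodular function can be minimized in strongly polynomial time~\cite{Sch}. Second, every symmetric submodular $g$ has a \emph{cut tree}, computable by polynomially many such minimizations~\cite{GH,GR,Que}. This is a tree $T$ on $V$ such that, for each edge $e$, the vertex set $F$ of either component of $T-e$ satisfies
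\begin{equation}
c(e):=g(F)=\min\{g(B):B\text{ separates }e\}.\label{eq:tight}
\end{equation}
In this sense the sets $F$ are \emph{tight}.

We root $T$ either at a vertex or at an edge. The \emph{parent edge} of a vertex $v$ is the first edge on the path from $v$ to the root. A root vertex has no parent edge, and a root edge is the parent edge of both its ends. If $v$ has parent edge $e$, let $c_v:=c(e)$, let $F_v$ be the component of $T-e$ containing $v$, and let $\ch(v)$ be the set of children of $v$, that is, its neighbors in $F_v$. The \emph{slack function} of $v$ is
\begin{equation}
\varphi_v(D):=g\Big(F_v\setminus\bigcup_{u\in D}F_u\Big)-c_v,\quad D\subseteq\ch(v).\label{eq:phi}
\end{equation}
The set in~\eqref{eq:phi} separates the parent edge of $v$, so $\varphi_v\geq0$ by~\eqref{eq:tight}. The sets $F_u$ with $u\in\ch(v)$ are disjoint, so $\varphi_v$ is submodular by~\eqref{eq:sub}. Moreover,
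\begin{equation}
\varphi_v(\emptyset)=0,\qquad\varphi_v(\ch(v))=g(v)-c_v.\label{eq:ends}
\end{equation}
For a cut $B$, let $D_v(B)$ be the set of children of $v$ that $B$ separates from $v$.

\section{Statement of results}

By~\eqref{eq:tight}, a cut that separates a tree edge $e$ has value at least $c(e)$. The excess over $c(e)$ has to pay for all the slacks together.

\begin{pro}[Slack decomposition]\label{pro:slack}
Let $B$ separate an edge $e$ of a cut tree of $g$, and root the tree at $e$. Then
\[
\sum_{v\in V}\varphi_v(D_v(B))\leq g(B)-c(e).
\]
\end{pro}

What does this say about a cut that is cheaper than many single vertices? By~\eqref{eq:ends}, those vertices have a large total slack, and the cut cannot afford to separate many of them from their children. This lets us merge many pairs of vertices without knowing the cut.

\begin{pro}[Contraction]\label{pro:con}
Let $g$ be symmetric submodular on $m$ vertices, let $s\geq1$ be an integer, and let $U$ be a set of $15s$ vertices. In polynomial time, one can compute a cut tree and a probability distribution on at most $2+2m/s$ sets, each consisting of $s$ tree edges, with the following property. For every cut $B$ with
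\[
g(B)<\min_{v\in U}g(v),
\]
the random set contains no edge separated by $B$ with probability at least $1/8$.
\end{pro}

The proposition concerns a single objective. However, if no single vertex dominates $B$, then every vertex is more expensive than $B$ in some objective. Applying the proposition to the objectives in turn gives the main theorem.

\begin{thm}[Pareto front]\label{thm:main}
Let $g_1,\dots,g_t$ be symmetric submodular functions on $n$ vertices, and let $\cH$ be hereditary.
\begin{enumerate}
\item[(a)] The Pareto front has $n^{O(t)}$ points.
\item[(b)] A deterministic algorithm computes the front, with a cut attaining each point, in time $n^{O(t\log 2t)}$.
\item[(c)] A randomized algorithm does so in time $n^{O(t)}$, with probability at least $1-1/n$.
\end{enumerate}
The constants in the exponents are absolute.
\end{thm}

Any criterion that is nondecreasing in each $g_i$ attains its minimum on the front. The theorem therefore solves the budgeted problem, the minimization of $\max_ig_i$, and the parametric problem of minimizing $\sum_i\mu_ig_i$ for all $\mu\geq0$ at once. In hypergraphs one can also recover tied solutions.

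\begin{cor}[Hypergraphs]\label{cor:hyp}
Let a hypergraph of arbitrary rank have $n$ vertices and $t$ nonnegative rational cost functions, with every hyperedge having positive cost in at least one of them. The Pareto-optimal cuts have $n^{O(t)}$ distinct cut-sets. For fixed $t$, these can be listed in deterministic polynomial time.
\end{cor}

In \emph{connectivity interdiction}~\cite{Zen}, each hyperedge has a nonnegative weight and a nonnegative removal price. One removes hyperedges within a budget so as to minimize the weight of a minimum cut.

\begin{cor}[Interdiction]\label{cor:int}
Connectivity interdiction in hypergraphs of arbitrary rank has a deterministic polynomial-time approximation scheme. With unit prices, it can be solved exactly in polynomial time.
\end{cor}

\section{Interpretation of the slack}

Why does the slack succeed where the count of near-minimum cuts fails? Let the vertices observe random variables $\mathsf{X}_v$, and take the symmetric submodular function
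\[
g(B)=I(\mathsf{X}_B;\mathsf{X}_{V\setminus B}).
\]
This is the mutual dependence of~\cite{chan} for a partition into two parts. Now give every vertex a copy of a common variable $\mathsf{Y}$ that is independent of $\mathsf{X}_V$, much as in the sunflower example of~\cite{chan}. Every cut value increases by $H(\mathsf{Y})$. In a hypergraph, this is the effect of a hyperedge containing all the vertices. When $H(\mathsf{Y})$ is large, every cut is nearly minimum, although the comparison between cuts has not changed.

Proposition~\ref{pro:slack} is unaffected. The term $H(\mathsf{Y})$ cancels in each $\varphi_v$ and also in $g(B)-c(e)$. In general, separating $e$ commits a cut to paying $c(e)$, and only the remainder is available for separating other edges. This resembles the complementary slackness argument of~\cite{chan}, in quantitative form. If $B$ is itself tight for $e$, all the slacks vanish. If it is not, their sum is bounded by the gap.

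For sources, Theorem~\ref{thm:main} has the following meaning. Suppose that the joint distribution is known only to be one of $t$ candidates, with $t$ fixed. Then polynomially many entropy evaluations suffice to find the split with the least worst-case mutual information.

\section{Counter-examples}

We first show that the exponent in Theorem~\ref{thm:main}(a) cannot be $o(t)$, even for graphs. Examples of this kind are known; see~\cite{BCX}. Let $t=2q$, and join two vertices $a$ and $z$ by $q$ internally disjoint paths, each with $\ell\geq2$ edges. Thus $n=q(\ell-1)+2$. The $j$-th edge of path $i$ costs $j$ in objective $2i-1$, costs $\ell+1-j$ in objective $2i$, and costs nothing in the others.

Any choice of one edge from each path is the cut-set of a cut $B$, and
\[
g_{2i-1}(B)+g_{2i}(B)=\ell+1\qquad(1\leq i\leq q).
\]
A cut $A$ that dominates $B$ has at most one edge of each path in its cut-set. It must separate $a$ from $z$, since otherwise each path would contribute an even number of edges and the cut-set would be empty. Hence $A$ cuts exactly one edge of each path, and domination forces it to cut the same edges as $B$. The front therefore has at least $\ell^q\geq(n/t)^{t/2}$ points.

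Next, symmetry cannot be omitted. On $V=\{1,\dots,n\}$, the modular functions
\[
g_1(B)=\sum_{v\in B}2^v,\qquad g_2(B)=\sum_{v\notin B}2^v
\]
have a constant sum, and $g_1$ is injective. All $2^n-2$ cuts are Pareto-optimal, with distinct values.

The same example shows that the hereditary constraint cannot be replaced by the requirement to separate two given vertices. Add vertices $a$ and $z$, and join each $v$ to $z$ at cost $(2^v,0)$ and to $a$ at cost $(0,2^v)$. The cut $B\cup\{a\}$ then has value $(g_1(B),g_2(B))$.

\section{Proofs of results}

The slack decomposition is obtained by uniting one side of the cut with the tight sets, working from the leaves toward the root.

\begin{proof}[Proof of Proposition~\ref{pro:slack}]
Start with $A:=B$ and process every vertex once, each after all its children. To process $v$, replace $A$ by $A\cup F_v$ if $v\in A$, and by $A\setminus F_v$ otherwise. This step moves only proper descendants of $v$. Therefore, when $v$ is about to be processed, $v$ and its children are on their original sides, and for each child $u$ the whole set $F_u$ is on the side of $u$.

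If $v\in A$, it follows that
\[
A\cap F_v=F_v\setminus\bigcup_{u\in D_v(B)}F_u.
\]
Then~\eqref{eq:sub} gives
\begin{align*}
g(A\cup F_v)&\leq g(A)+g(F_v)-g(A\cap F_v)\\
&=g(A)-\varphi_v(D_v(B)).
\end{align*}
If $v\notin A$, the same computation for $V\setminus A$, together with symmetry, gives this bound for $g(A\setminus F_v)$.

The ends of $e$ never move, and $B$ separates them. So the final set $A$ is one of the two components of $T-e$ and has value $c(e)$. Adding the inequalities for all $v$ proves the claim.
\end{proof}

To use the decomposition, we distribute the total slack of each vertex over its child edges. This gives a rate vector on the edges of the tree. Every sufficiently cheap cut either avoids the heaviest tree edges or separates edges of small total rate.

\begin{proof}[Proof of Proposition~\ref{pro:con}]
\emph{Construction.} Compute a cut tree $T$. By Lemma~\ref{lem:sep} in Appendix~\ref{app:clar}, there is a vertex $z$ such that the components of $T-z$ can be divided into two groups, whose vertex sets $N_1$ and $N_2$ each contain at least $4s$ vertices of $U$. Root $T$ at $z$.

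For $a\in\{1,2\}$, take $4s$ vertices of $U\cap N_a$ and sort them by $c_v$. Let $U_a^+$ consist of $s$ vertices with the largest values, and let $U_a^-$ consist of the other $3s$. Let $E_a$ be the set of parent edges of the vertices in $U_a^+$.

Call $a$ \emph{regular} if $d_v:=g(v)-c_v>0$ for all $v\in U_a^-$. Suppose that $a$ is regular. For each $v\in U_a^-$, Lemma~\ref{lem:rate} and~\eqref{eq:ends} give a nonnegative vector $y^v$ on $\ch(v)$ with
\begin{equation}
y^v(\ch(v))=d_v,\qquad y^v(D)\leq\varphi_v(D)\label{eq:rate}
\end{equation}
for all $D\subseteq\ch(v)$. Give the edge from $v$ to its child $u$ the rate $p(vu):=y^v_u/d_v$. Each of these edges has rate at most $1$, and their rates sum to $3s$.

List these edges in nonincreasing order of rate. Divide the list into consecutive groups $G_1,\dots,G_J$ of exactly $s$ edges, followed by a remainder $G_{J+1}$ of fewer than $s$ edges. Then $J\leq m/s$. Let $q_j$ be the least rate in $G_j$. We have $p(G_{j+1})\leq sq_j$ for $1\leq j\leq J$, and so
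\begin{equation}
\sum_{j=1}^Jq_j\geq\frac{3s-p(G_1)}{s}\geq2.\label{eq:q}
\end{equation}

The random set is drawn as follows. Choose $a$ uniformly and toss a fair coin. If the coin shows heads, or if $a$ is not regular, return $E_a$. Otherwise return one of the groups $G_1,\dots,G_J$ for $a$, choosing $G_j$ with probability proportional to $q_j$. There are at most $2+2m/s$ possible outcomes.

\emph{Analysis.} Put $b:=\min_{v\in U}g(v)$, and let $B$ be a cut with $g(B)<b$. Among the tree edges separated by $B$, let $e$ maximize $c(e)$. By~\eqref{eq:tight},
\[
c(e)\leq g(B)<b.
\]
Choose $a$ such that $N_a$ does not contain the end of $e$ farther from $z$. For $v\in N_a$, the path from $v$ to $e$ then passes through $z$. Hence $c_v$, $\ch(v)$ and $\varphi_v$ are the same whether $T$ is rooted at $z$ or at $e$.

If $c_v>c(e)$ for all $v\in U_a^+$, then $B$ separates no edge of $E_a$, by the choice of $e$. This set is returned with probability at least $1/4$.

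Otherwise $c_v\leq c(e)$ for all $v\in U_a^-$, and therefore
\[
d_v\geq b-c(e)>0\qquad(v\in U_a^-).
\]
In particular, $a$ is regular. By~\eqref{eq:rate}, Proposition~\ref{pro:slack} and the nonnegativity of the slacks, the total rate of the edges separated by $B$ is
\begin{align*}
\sum_{v\in U_a^-}\frac{y^v(D_v(B))}{d_v}
&\leq\frac{\sum_{v\in U_a^-}\varphi_v(D_v(B))}{b-c(e)}\\
&\leq\frac{g(B)-c(e)}{b-c(e)}<1.
\end{align*}
Thus the groups $G_j$ that contain a separated edge have $\sum q_j<1$. By~\eqref{eq:q}, the remaining groups carry more than half of the probability. The choice of $a$ and the coin contribute a factor $1/4$, which gives the bound $1/8$.
\end{proof}

The main theorem is proved by repeating these contractions. We go through the objectives in order, so that choosing the right one costs only a constant factor in probability per contraction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
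A \emph{run} of the following procedure maintains a partition $\cP$ of $V$, initially the partition into singletons.
\begin{enumerate}
\item Merge all blocks that are not in $\cH$ into one block. Let $m:=|\cP|$.
\item If $m<17t$, output every admissible cut that is a union of blocks, and stop.
\item Output every block that is in $\cH$. Set $s:=\lfloor m/(17t)\rfloor$ and $i:=1$.
\item Toss a fair coin repeatedly until it has shown heads $t$ times, acting on each toss as follows.
\begin{itemize}
\item On heads, let $U$ consist of $15s$ current blocks with the largest values of $g_i$, breaking ties by a fixed rule. Apply Proposition~\ref{pro:con} to $g_i$ on the ground set $\cP$, draw a set of $s$ edges, and merge the blocks along these edges.
\item On tails, increase $i$ by one. If $i>t$, stop.
\end{itemize}
\item Return to step 1.
\end{enumerate}
Call steps 3 and 4 a \emph{phase}. The edges drawn form a forest, so each head reduces the number of blocks by exactly $s$. At least $m-ts\geq15s$ blocks remain throughout the phase, so $U$ is always defined.

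Since $s\geq m/(34t)$, a completed phase reduces the number of blocks by at least $m/34$. A phase requires $m\geq17$, so there are at most $34\ln n$ phases. A run outputs at most $34n+2^{17t}$ sets, all of which are admissible cuts.

Fix an admissible cut $B$. We claim that
\begin{equation}
\Pr\{\text{some output dominates }B\}\geq n^{-118t}.\label{eq:success}
\end{equation}
Say that $B$ \emph{survives} as long as it is a union of blocks. Step 1 preserves survival, because every block contained in $B$ is in $\cH$. If $B$ survives until the run stops at step 2, it is output.

Now consider a phase at whose start $B$ survives, and suppose that no block output in step 3 dominates $B$. Call a block $C$ \emph{$i$-heavy} if $g_i(C)>g_i(B)$. With at most one exception, every block at the start of the phase is in $\cH$, and hence is $i$-heavy for some $i$.

Call a toss \emph{correct} if it shows heads when there are at least $15s$ current $i$-heavy blocks, and tails otherwise. Given the past, each toss is correct with probability $1/2$. After a correct head, all blocks in $U$ are $i$-heavy. So, by Proposition~\ref{pro:con}, a surviving $B$ continues to survive with probability at least $1/8$.

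If all tosses are correct, the run cannot stop in step 4. Suppose that it did. There would have been at most $t-1$ heads, each involving at most $2s$ blocks in merges. Thus at least $m-1-2s(t-1)$ of the blocks output in step 3 would have remained unchanged. Each of these is $i$-heavy for some $i$, and was present at the correct tail that increased $i$. There are therefore at most $t(15s-1)$ of them. This gives
\[
m\leq17st-2s-t+1<17st,
\]
contrary to the definition of $s$.

A phase has at most $2t-1$ tosses and $t$ draws. Hence it is completed with $B$ surviving with conditional probability at least $2^{-(2t-1)}8^{-t}\geq32^{-t}$. Over all the phases, the probability of an output dominating $B$ is at least $32^{-34t\ln n}\geq n^{-118t}$. This proves~\eqref{eq:success}.

(a) An admissible cut that dominates a Pareto-optimal cut has the same vector of values. By~\eqref{eq:success}, each point of the front is attained by an output with probability at least $n^{-118t}$. Summing over the points shows that their number is at most
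\[
N:=n^{118t}(34n+2^{17t})=n^{O(t)}.
\]

(b) Follow every outcome of every random choice. Each draw has at most $2+2m/s\leq70t$ outcomes, so each phase has at most $4^t(70t)^t$ outcomes. The number of runs is at most
\[
(280t)^{34t\ln n}=n^{O(t\log2t)},
\]
and each takes time $n^{O(t)}$. By~\eqref{eq:success}, every admissible cut is dominated by an output of some run. The minimal vectors among all the outputs are therefore exactly the front.

(c) Perform $\lceil n^{118t}\ln(nN)\rceil$ independent runs and keep the minimal vectors. A given point of the front is missed with probability at most $1/(nN)$. The union bound completes the proof.
\end{proof}

Ties between different cut-sets are removed by adding two objectives.

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $w>0$ be the sum of the $t$ cost functions. Number the hyperedges $e_1,e_2,\dots$, put $\rho(e_j):=2^j$, and choose $K$ with $Kw\geq\rho$. Add the two nonnegative cost functions $\rho$ and $Kw-\rho$. They have polynomial encoding length.

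Let $B$ be Pareto-optimal for the original objectives, and let an admissible cut $A$ dominate $B$ in all $t+2$ objectives. The original values of $A$ and $B$ agree, so $w(\delta(A))=w(\delta(B))$. The inequalities for the two new objectives then force $\rho(\delta(A))=\rho(\delta(B))$, and so $\delta(A)=\delta(B)$.

Thus each Pareto-optimal cut-set gives its own point on the enlarged front, and every cut attaining that point has this cut-set. Apply Theorem~\ref{thm:main} with $t+2$ objectives, and keep the cuts whose first $t$ values are minimal.
\end{proof}

Corollary~\ref{cor:int} is proved in Appendix~\ref{app:int}.

\section{Conclusion}

Multiobjective minimum cut is solvable in deterministic polynomial time for any fixed number of objectives, in hypergraphs of any rank and for all symmetric submodular functions. The largest possible Pareto front has $n^{\Theta(t)}$ points for each fixed $t\geq2$ and large $n$.

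The proof starts from the tight sets of a cut tree, one objective at a time. Taking unions with these sets bounds the total slack of a cut by its excess over a single tight value. The slack then supplies rates for merging vertices, and no bound on the number of near-minimum cuts is needed.

The counter-examples show that the result does not extend to asymmetric functions or to prescribed terminals. We do not know whether the factor $\log2t$ can be removed from the deterministic exponent. We have not tried to optimize the constants.

\appendices

\section{Clarifications}\label{app:clar}

The first lemma is the greedy construction of Edmonds~\cite{Edm}. The second is the usual centroid argument for trees.

\begin{lem}[Rate vector]\label{lem:rate}
Let $\varphi\geq0$ be submodular on the subsets of a finite set $S$, with $\varphi(\emptyset)=0$. One can compute in polynomial time a vector $y\geq0$ such that $y(S)=\varphi(S)$ and $y(D)\leq\varphi(D)$ for all $D\subseteq S$.
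\end{lem}

\begin{proof}
Put $\psi(D):=\min\{\varphi(D'):D\subseteq D'\subseteq S\}$. This function is nondecreasing and at most $\varphi$, with $\psi(\emptyset)=0$ and $\psi(S)=\varphi(S)$. It is submodular, as one sees by applying the submodularity of $\varphi$ to the minimizers for two sets. Each of its values is found by one submodular minimization.

Write $S=\{1,\dots,r\}$ and $S_j=\{1,\dots,j\}$, and let $y_j:=\psi(S_j)-\psi(S_{j-1})$. Then $y\geq0$ and $y(S)=\varphi(S)$. For $j\in D$, submodularity gives
\[
y_j\leq\psi(D\cap S_j)-\psi(D\cap S_{j-1}).
\]
Summing over $j\in D$ yields $y(D)\leq\psi(D)\leq\varphi(D)$.
\end{proof}

\begin{lem}[Tree separator]\label{lem:sep}
Let $15s$ vertices of a tree $T$ be marked, where $s\geq1$. One can find in polynomial time a vertex $z$ and a division of the components of $T-z$ into two groups, each containing at least $4s$ marked vertices.
\end{lem}

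\begin{proof}
Start with any vertex $z$. While some component of $T-z$ contains more than half of the marked vertices, move $z$ to its neighbor in that component. The walk never reverses a step, so it stops.

If some component now has at least $5s$ marked vertices, take it as the first group. Otherwise, add components to the first group until it has at least $5s$. In both cases the first group has between $5s$ and $10s$ marked vertices. The second has at least $15s-1-10s\geq4s$.
\end{proof}

\section{Computations for interdiction}\label{app:int}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
Let $E$ be the set of hyperedges, with weights $w$, prices $\pi$ and budget $\beta\geq0$. Hyperedges of weight zero may be discarded. For $E'\subseteq E$, consider the two objectives
\[
g_1(B)=\pi(\delta(B)\cap E'),\qquad g_2(B)=w(\delta(B)\setminus E').
\]
If $g_1(B)\leq\beta$, then removing $\delta(B)\cap E'$ is feasible and leaves a cut of weight $g_2(B)$. Theorem~\ref{thm:main} minimizes $g_2$ subject to $g_1\leq\beta$ in polynomial time. It remains to give a short list of sets $E'$ that contains a good one.

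Let an optimal solution have cut-set $\Delta$ and removed set $R\subseteq\Delta$, and put $L:=\Delta\setminus R$. With unit prices, we may take $R$ to be the intersection of $\Delta$ with a prefix of $E$ in nonincreasing order of weight. Trying all prefixes as $E'$ gives the exact optimum.

For general prices, let $q:=\lceil1/\varepsilon\rceil$. If $|L|\leq q$, then $E':=E\setminus L$ gives the optimum. Otherwise, let $H$ consist of $q$ heaviest members of $L$, and let $\omega$ be the least weight in $H$. Then $\omega\leq\varepsilon w(L)$. Divide $E\setminus H$ into the set $E^+$ of hyperedges of weight greater than $\omega$ and the set $E^-$ of the others. Note that $\Delta\cap E^+\subseteq R$.

Sort $E^-$ in nondecreasing order of $\pi/w$. Let $P$ be the longest prefix with $\pi(\Delta\cap(E^+\cup P))\leq\beta$, and put $E':=E^+\cup P$. The set $\Delta\cap P$ is the greedy knapsack solution in $\Delta\cap E^-$ for the budget $\beta-\pi(\Delta\cap E^+)$. The set $R\cap E^-$ fits the same budget. The greedy solution falls short of the optimum by at most one item, so
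\[
w(\Delta\cap P)\geq w(R\cap E^-)-\omega.
\]
Consequently,
\[
w(\Delta\setminus E')\leq w(L)+\omega\leq(1+\varepsilon)w(L).
\]
The set $E'$ is determined by at most $q$ hyperedges and the length of a prefix. Hence $|E|^{O(q)}$ candidates suffice.
\end{proof}

\end{document}
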